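\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\G}{\Gamma}
\newcommand{\tG}{\tilde\Gamma}
\newcommand{\bten}{\mathbin{\bar\otimes}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\hgt}{\operatorname{ht}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
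\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Superrigid left-right wreath products]
{$W^*$-superrigidity for left-right wreath products over general non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be any finitely generated non-amenable icc group and let $A_0$ be any infinite countable group. We show that the groups having the same von Neumann algebra as $A_0\wr_\G(\G\times\G)$ are exactly the left-right wreath products over $\G$ whose base has the same tracial von Neumann algebra as $A_0$. Non-amenability is necessary. We also treat finite bases, under a mild condition on the finite subgroups of $\G$. In particular, for an infinite, finitely generated, torsion free, icc group $\G$, the group $\mathbb Z/2\mathbb Z\wr_\G(\G\times\G)$ is $W^*$-superrigid if and only if $\G$ is non-amenable.
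\end{abstract}

\maketitle

\section{Introduction}

The left regular representation $\{u_g\}_{g\in G}$ of a countable group $G$ generates a von Neumann algebra $\cL(G)$ \cite{MvN43}. For infinite $G$, this is a II$_1$ factor exactly when $G$ is {\it icc}, i.e.\ has infinite non-trivial conjugacy classes. How much of $G$ survives in $\cL(G)$ depends heavily on the group. All icc amenable groups give the same factor \cite{Co76}. At the other extreme, Popa's deformation/rigidity theory has produced groups that can be rebuilt from their factors. The first ones are due to Ioana, Popa and Vaes \cite{IPV10}, and later ones can be found in \cite{BV12,Be14,CI17,CD-AD20,CD-AD21,CIOS21,DV24,CD26}. Property (T) alone does not guarantee this behavior \cite{Zh26}.

We use the terminology of \cite{IPV10,CD-AD21}. A character $\eta$ of $G$ and a group isomorphism $\delta:G\to H$ give a $\ast$-isomorphism $\Psi_{\eta,\delta}:\cL(G)\to\cL(H)$, $u_g\mapsto\eta(g)v_{\delta(g)}$. The group $G$ is {\it $W^*$-superrigid} if, for every countable group $H$, every $\ast$-isomorphism $\cL(G)\to\cL(H)$ is of the form $\ad(w)\circ\Psi_{\eta,\delta}$. It is {\it abstractly $W^*$-superrigid} if $\cL(G)\cong\cL(H)$ implies $G\cong H$. Abstract $C^*$-superrigidity is defined in the same way using $C^*_r(G)$.

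This paper is about the {\it left-right wreath products} $A_0\wr_\G(\G\times\G)$, where $\G\times\G$ acts on $\G$ by left and right multiplication. Berbec and Vaes \cite{BV12} proved that $\mathbb Z/2\mathbb Z\wr_\G(\G\times\G)$ is $W^*$-superrigid when $\G$ is an icc hyperbolic group or a non-amenable free product. They expected the same for most non-amenable icc groups. Berbec \cite{Be14} added weakly amenable groups with positive first $\ell^2$-Betti number. Donvil and Vaes \cite{DV24,DV25} obtained cocycle twisted, virtual and quantum versions over weakly amenable bi-exact groups. Arbitrary bases $A_0$ were first handled by Chifan, Diaz-Arias and Drimbe \cite[Theorem A and Section 7]{CD-AD21}. They require $\G$ to be icc, torsion free, bi-exact, weakly amenable and to have property (T). All these works need a rank one or free product type hypothesis on $\G$, which serves to locate the core of the wreath product through a structure theorem for normalizers.

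Our main result shows that no hypothesis of this type is needed.

\begin{main}\label{A}
Let $\G$ be a finitely generated, non-amenable, icc group and let $A_0$ be a non-trivial countable group. If $A_0$ is finite, assume in addition one of the following:
\begin{enumerate}
\item[(a)] $\G$ has property (T);
\item[(b)] all sufficiently large finite subgroups of $\G$ have amenable centralizer (e.g.\ $\G$ is torsion free, or its finite subgroups have bounded order).
\end{enumerate}
Denote $G=A_0\wr_\G(\G\times\G)$. Let $H$ be any countable group and let $\Theta:\cL(G)\to\cL(H)$ be a $\ast$-isomorphism.

Then there exist a group $\Sigma_0$, an identification $H=\Sigma_0\wr_\G(\G\times\G)$, a trace preserving $\ast$-isomorphism $\theta:\cL(A_0)\to\cL(\Sigma_0)$, a character $\eta$ of $\G\times\G$ and a unitary $w\in\cL(H)$ such that
\[
\Theta(xu_g)=\eta(g)\,w\,\theta^{\otimes\G}(x)v_g\,w^*,\quad\text{for all }x\in\cL(A_0)^{\bten\G}\text{ and }g\in\G\times\G.
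\]
\end{main}

Conversely, any such data define a $\ast$-isomorphism. Thus, for infinite bases, Theorem \ref{A} removes property (T), bi-exactness, weak amenability and torsion freeness from \cite[Theorem A]{CD-AD21}. For finite bases, either one of property (T) and torsion freeness suffices. The next result shows that, for infinite bases, the range of finitely generated icc groups $\G$ in Theorem \ref{A} is optimal.

\begin{main}\label{B}
Let $\G$ be an infinite amenable icc group, let $A_0$ be a non-trivial countable group and denote $G=A_0\wr_\G(\G\times\G)$. Then $\cL(G)\cong\cL(G\times S_\infty)$, and $G\times S_\infty$ is not a left-right wreath product over $\G$.
\end{main}

Finite generation cannot simply be omitted either. As noticed in \cite{BV12}, central sequences in $\G$ can make $\cL(G)$ a McDuff factor; this happens for $\G=\oplus_{\mathbb N}\mathbb F_2$. We use finite generation only through the weaker condition $(\ast)$ of Section \ref{Sec:LR}, which also holds for $\mathbb F_\infty$.

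For a trace preserving automorphism $\phi$ of $\cL(\Sigma_0)$, let $\Phi_\phi$ be the automorphism of $\cL(\Sigma_0\wr_\G(\G\times\G))$ which is $\phi^{\otimes\G}$ on the core and the identity on $\cL(\G\times\G)$.

\begin{mcor}\label{C}
Let $G=A_0\wr_\G(\G\times\G)$ be as in Theorem \ref{A}. Then the following hold:
\begin{enumerate}
\item If $A_0$ is abstractly $W^*$-superrigid, then so is $G$. More precisely, every $\ast$-isomorphism $\cL(G)\to\cL(H)$ is of the form $\ad(w)\circ\Phi_\phi\circ\Psi_{\eta,\delta}$.
\item If $A_0=\mathbb Z/2\mathbb Z$ or $\mathbb Z/3\mathbb Z$, then $G$ is $W^*$-superrigid.
\end{enumerate}
\end{mcor}

Part (2) confirms the expectation of Berbec and Vaes for all finitely generated groups with finite subgroups of bounded order. It applies to every finitely generated non-amenable icc group that is linear in characteristic zero. To our knowledge it is new already for ${\rm PSL}_3(\mathbb Z)$ and $\mathbb F_2\times\mathbb F_2$. We also obtain the following extension of \cite[Corollary E]{CD-AD21}.

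\begin{mcor}\label{D}
Let $\G$ be a finitely generated, non-amenable, icc group and let $A_0$ be a non-trivial abstractly $W^*$-superrigid group with trivial amenable radical. Then $A_0\wr_\G(\G\times\G)$ is abstractly $C^*$-superrigid.
\end{mcor}

One would like to have Theorem \ref{A} for finite $A_0$ without (a) or (b), and we do not prove this. For instance, the case of a finite base over Thompson's group $V$ is left open, and we do not recover those examples of \cite{BV12,Be14} that satisfy neither (a) nor (b). These conditions are used only in Claim 1 of the proof of Theorem \ref{Th:acting}. We do not consider amplifications, cocycle twists, or the more general coinduced groups of \cite{CD-AD21}.

{\bf Comments on the proof.} As in \cite{PV09,Io10,IPV10}, we study the comultiplication $\Delta$ of the unknown group $H$. We rely on Popa's intertwining and spectral gap methods \cite{Po03,Po06} and on the height theorem of \cite{IPV10}. The difficulty is that $\G$ may have many non-amenable centralizers, so the spectral gap hypothesis cannot be checked directly. We get around this with an antiunitary symmetry which allows us to treat $\Delta$ as if it were invertible (Lemma \ref{L:flip}). It is an analogue of the flip on the self-couplings used by Furman \cite{Fu99} in measure equivalence. For related uses of couplings and flips, see \cite{Sa09,IPR19,IM19,DD25}. The other two main ingredients are a criterion for recognizing subgroups of $H$ (Theorem \ref{Th:subgroup}), and the fact that $\Delta$ cannot move an infinite part of the core into the acting group (Proposition \ref{P:key}).

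\section{Preliminaries on countable groups and von Neumann algebras}

\subsection{Terminology} All groups are countable. For a subgroup $L\leqslant G$ we denote by $N_G(L)$ its normalizer, by $E_L:\cL(G)\to\cL(L)$ the trace preserving conditional expectation and by $e_L$ the Jones projection. We identify $\langle\cL(G),e_L\rangle$ with $\ell^\infty(G/L)\rtimes G$. We write $\hat x$ for an element $x$ of a tracial von Neumann algebra viewed in its $L^2$-space. Recall that the Fourier support of an element of $\cL(L)'\cap\cL(G)$ consists of elements with finite $L$-conjugacy class.

The {\it height} of $x\in\cL(K)$ is $\hgt_K(x)=\max_{g\in K}|\tau(xu_g^*)|$.

\begin{theorem}[{\cite[Theorem 3.1]{IPV10}}]\label{Th:IPV}
Let $K,\Lambda$ be icc groups with $\cL(K)=\cL(\Lambda)$. If $\inf_{h\in\Lambda}\hgt_K(v_h)>0$, then there exist a unitary $w\in\cL(K)$, a character $\eta$ of $K$ and an isomorphism $\delta:K\to\Lambda$ such that $wu_gw^*=\eta(g)v_{\delta(g)}$, for all $g\in K$.
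\end{theorem}

\subsection{Left-right wreath products}\label{Sec:LR} Let $\G$ be an infinite group satisfying
\begin{enumerate}
\item[$(\ast)$] every finite index subgroup of $\G$ contains a finite set whose centralizer in $\G$ is trivial.
\end{enumerate}
Such a group is icc, and every finitely generated icc group satisfies $(\ast)$.

The group $\tG=\G\times\G$ acts on $I=\G$ by $(g,h)i=gih^{-1}$. Its subgroups $\G_1=\G\times1$ and $\G_2=1\times\G$ act freely and transitively. Let $o\in I$ be the neutral element; its stabilizer is the diagonal subgroup $\G_0$. For $J\subset I$, we denote by $\Stab(J)\leqslant\tG$ its pointwise stabilizer and by $A_0^J$ the direct sum of copies of $A_0\neq1$ indexed by $J$. Put $A=A_0^I$ and $G=A\rtimes\tG$, an icc group. For $g=a\gamma\in G$, let $|g|$ be the size of the support of $a$.

The group $G$ acts on $I$ through $\tG$, and on $X=I\times A_0$ by $a\gamma\cdot(i,b)=(\gamma i,a_{\gamma i}b)$. The stabilizers of $i\in I$ and $(i,b)\in X$ are
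\[
B_i=A\rtimes\Stab(i)=A_0^i\times C_i\quad\text{and}\quad C_i=A_0^{I\setminus\{i\}}\rtimes\Stab(i),
\]
respectively. We write $B=B_o$. For finite $F\subset I$ we put $R_F=A_0^F\times\Stab(F)$, so that $R_\emptyset=\tG$.

\begin{lemma}\label{L:groups} The following hold:
\begin{enumerate}
\item Every coset of a finite index subgroup of $\G$ contains a finite set $F$ with $\cap_{i\in F}B_i=A$.
\item $B_i\cap B_j\cap B_k\leqslant B_{ij^{-1}k}$, for all $i,j,k\in I$.
\item If $a,a'\in A$ and $a_i\neq a_i'$, then a finite index subgroup of $a\tG a^{-1}\cap a'\tG a'^{-1}$ is contained in $B_i$.
\item The trivial coset is the only finite orbit of $\tG\curvearrowright G/\tG$, and of $\G_0\curvearrowright\tG/\G_0$. A coset $g\G_0\in G/\G_0$ has finite $\G_0$-orbit only if $g\in A_0^o\times\G_0$. The elements of $G$ with finite $\G_0$-conjugacy class are those of $A_0^o$.
\end{enumerate}
\end{lemma}

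{\it Proof.} If $o\in F$, then $\Stab(F)=\{(g,g):g\in C_\G(F)\}$, so (1) follows from $(\ast)$ by translation. Part (2) is immediate. The group in (3) preserves the finite set $\{j:a_j\neq a'_j\}$. Part (4) holds because $\tG$ has infinite orbits on $I$, while $\G_0$ has infinite orbits on $I\setminus\{o\}$ and, by conjugation, on $\tG\setminus\{1\}$.
\hfill$\blacksquare$

We fix a finite set $F_0\subset I$ with $\cap_{i\in F_0}B_i=A$.

\section{A flip technique for intertwining and relative amenability}\label{Sec:flip}

In this section $G$ and $H$ are arbitrary groups with $\cM=\cL(G)=\cL(H)$ as tracial von Neumann algebras. Let $\Delta:\cM\to\cM\bten\cM$ be given by $\Delta(v_h)=v_h\otimes v_h$, for $h\in H$.

{\bf Notation.} Put $\cP=\cM\bten\cM$ and $\cH=L^2(\cP)$. Let $\cN=\cM\bten\mathbb B(\ell^2(G))$ be the commutant of the right action of $\cM\otimes1$ on $\cH$. For $g\in G$, let $\lambda_g\in\cN$ be left multiplication by $\Delta(u_g)$, and let $\rho_g\in\cN$ be right multiplication by $1\otimes u_g^*$. Then $\alpha_g=\ad(\lambda_g)$ and $\beta_g=\ad(\rho_g)$ are commuting actions of $G$ on $\cN$. For $S\subset G$, let $P_S$ be the projection onto $L^2(\cM)\otimes\ell^2(S)$. For $L\leqslant G$ put
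\[
\cN_L=\cN^{\beta(L)}=\langle\cP,P_L\rangle=\cM\bten(\ell^\infty(G/L)\rtimes G).
\]
In particular, $\cN_G=\cP$. The formula $W_L(T)=\sum_{gL\in G/L}\beta_g(T)$ defines the canonical operator valued weight from $\cN_L$ to $\cP$, and $\Tr_L=\tau\circ W_L$ is the canonical trace of $\cN_L$.

\subsection{Tight vectors} We need a form of Popa's intertwining technique \cite{Po03} that keeps track of the intertwiners.

\begin{definition}
Let $K,L\leqslant G$. A vector $\xi\in\cH$ is {\it $(K,L)$-tight} if
\[
\sup_{k\in K}\|(1-P_{\cF L})\lambda_k\xi\|\to0
\]
as the finite set $\cF$ increases to $G$. We denote by $z(K,L)$ the projection onto the closed subspace of such vectors, and we put $s(K,L)=\vee_{g\in G}\,z(K,gLg^{-1})$.
\end{definition}

In the usual notation, $s(K,L)\neq0$ means $\Delta(\cL(K))\prec\cM\bten\cL(L)$, and $s(K,L)=1$ means $\Delta(\cL(K))\prec^s\cM\bten\cL(L)$. Clearly $z(K,L)$ decreases with $K$, increases with $L$, and is unchanged if $L$ is replaced by a finite index subgroup. Also, $\beta_g(z(K,L))=z(K,gLg^{-1})$.

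\begin{lemma}\label{L:tight} Let $K,K',L,L'\leqslant G$. Then the following hold:
\begin{enumerate}
\item $z(K,L)$ is the join of the supports of the $\alpha(K)$-invariant positive elements $T\in\cN_L$ with $\Tr_L(T)<\infty$. It suffices to use those with $W_L(T)\leq1$.
\item Given countably many subgroups $L_m$, there is a sequence $(k_n)_n\subset K$ such that $P_{\cF L_m}\lambda_{k_n}\xi\to0$, for all $m$, all finite $\cF\subset G$ and all $\xi\perp z(K,L_m)\cH$.
\item $z(K,L)z(K,L')=z(K,L\cap L')$. If $K\leqslant K'$, then $z(K',L')$ commutes with $z(K,L)$.
\item If $K$ and $K'$ normalize each other, then $z(KK',L)=z(K,L)z(K',L)$.
\end{enumerate}
\end{lemma}

By (1), $z(K,L)$ is central in $\cN_L^{\alpha(K)}$, and $\alpha_g(z(K,L))=z(gKg^{-1},L)$. Hence $s(K,L)$ is a central projection of $\cP^{\alpha(K)}$ which is invariant under $\alpha(N_G(K))$. We will use these facts freely.

{\it Proof.} For $T\in\cN_L$ and $y\in\cP$ we have
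\begin{equation}\label{HS}
\|T\hat y\|^2=\Tr_L(TyP_Ly^*T^*)\leq\|y\|^2\Tr_L(TT^*).
\end{equation}
Let $z'(L)$ be the join in (1). If $T$ is as in (1), then \eqref{HS}, applied to $(1-P_{\cF L})T$ and $\Delta(u_k)y$, shows that $T\hat y$ is tight. Thus $z'(L)\leq z(K,L)$.

Take finitely many triples $(L_m,\cF_m,\xi_m)$ with $\cF_m$ finite and $z'(L_m)\xi_m=0$. Let $(T_m)_m$ be the element of minimal norm in the closed convex hull of $\{(\alpha_k(P_{\cF_mL_m}))_m:k\in K\}$ in $\oplus_mL^2(\cN_{L_m})$. Each $T_m$ is an $\alpha(K)$-invariant positive contraction with $\Tr_{L_m}(T_m^2)<\infty$, so $T_m\xi_m=0$. By \eqref{HS} the approximating convex combinations converge strongly. Hence $\inf_{k\in K}\sum_m\|P_{\cF_mL_m}\lambda_k\xi_m\|^2=0$. By separability, (2) holds with $z'(L_m)$ in place of $z(K,L_m)$. It follows that a vector killed by $z'(L)$ is orthogonal to all tight vectors, so $z'(L)=z(K,L)$. Finally, $W_L(T)\in L^1(\cP)$ commutes with $\lambda(K)$, so we may compress $T$ by its spectral projections and rescale. This proves (1) and (2).

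(3) Take $(k_n)_n$ as in (2) for $L$ and $L'$. Then $\limsup_n\|P_{\cF L}\lambda_{k_n}\xi-\lambda_{k_n}z(K,L)\xi\|\to0$ as $\cF\nearrow G$, for all $\xi\in\cH$, and similarly for $L'$. As $P_{\cF L}$ and $P_{\cF L'}$ commute, so do $z(K,L)$ and $z(K,L')$. Since $\cF L\cap\cF L'$ is a finite union of left cosets of $L\cap L'$, their product is $z(K,L\cap L')$. If $K\leqslant K'$, then $p=z(K',L')\leq z(K,L')$, so $pz(K,L)=pz(K,L\cap L')$. This element is self-adjoint because $p\in\cN_{L\cap L'}^{\alpha(K)}$.

(4) The projection $z(K',L)$ is $\alpha(K)$-invariant, so $p=z(K,L)z(K',L)-z(KK',L)$ is an $\alpha(KK')$-invariant projection. If $p\neq0$, there is a non-zero $\alpha(K')$-invariant positive $T=pTp\in\cN_L$ of finite trace. Let $T_0$ be its orthogonal projection onto the $\alpha(K)$-invariant vectors of $L^2(\cN_L)$. Then $T_0=pT_0p$ is bounded, positive and $\alpha(KK')$-invariant. It is non-zero because $p\leq z(K,L)$. This contradicts $pz(KK',L)=0$.
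\hfill$\blacksquare$

We say that $K$ is {\it $\Delta$-amenable relative to $L$} if $\cN_L$ has an $\alpha(K)$-invariant state which restricts to $\tau$ on $\cP$. This is the amenability of $\Delta(\cL(K))$ relative to $\cM\bten\cL(L)$, in the sense of \cite{OP07}. The property holds for $K=1$, and it passes to subgroups and conjugates of $K$. By averaging the state, it also passes to any group in which $K$ is co-amenable.

\subsection{The flip} Identify $\cH$ with $\ell^2(H\times H)$ and let $U$ be the antiunitary involution given by $U\delta_{(a,b)}=\delta_{(b^{-1}a,b^{-1})}$. It commutes with right multiplication by $v_h\otimes1$, so $T^\sharp=UTU$ defines an antilinear automorphism of $\cN$. Moreover, $\Delta(v_h)^\sharp$ is right multiplication by $1\otimes v_h^*$. By antilinearity and normality, $\Delta(x)^\sharp$ is right multiplication by $1\otimes x^*$, for every $x\in\cM$. Therefore
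\begin{equation}\label{flip}
\lambda_g^\sharp=\rho_g\quad\text{and}\quad\alpha_g(T)^\sharp=\beta_g(T^\sharp),\quad\text{for all }g\in G,\ T\in\cN.
\end{equation}
In particular, $\cN^{\alpha(G)}=\cP^\sharp$ is a finite von Neumann algebra containing $\rho(G)$.

\begin{lemma}\label{L:flip} Let $K,K',L\leqslant G$. Then the following hold:
\begin{enumerate}
\item If $z(K,L)z(L,K')^\sharp\neq0$, then $[K:K\cap K']<\infty$. In particular, $z(K,1)=0$ when $K$ is infinite.
\item Let $(L_m)_m$ be subgroups that are $\Delta$-amenable relative to $K'$. If $\prod_m\cN_{L_m}$ has a state which is invariant under the diagonal action $\alpha(K)$, then $G/K'$ has a $K$-invariant mean.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) By Lemma \ref{L:tight}(1) and \eqref{flip}, there are positive $T,T'\in\cN_L$ with $TT'\neq0$ such that $T$ is $\alpha(K)$-invariant of finite trace, $T'$ is $\alpha(K')$-invariant, and $\sum_{gK'}\alpha_g(T')\leq1$. Then $gK'\mapsto\Tr_L(T\alpha_g(T'))$ is a summable $K$-invariant function on $G/K'$. It is positive at the trivial coset, whose orbit must therefore be finite. For the last assertion take $L=K'=1$.

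(2) Let $\varphi_m$ be an $\alpha(L_m)$-invariant state on $\cN_{K'}$ which restricts to $\tau$. View $S\subset G/K'$ as a subset of $G$, so that $P_S\in\cN_{K'}$. Since $0\leq\varphi_m(xP_Sx^*)\leq\|x\|_2^2$, the formula
\[
\langle\Xi_m(S)\hat x,\hat y\rangle=\varphi_m(xP_Sy^*),\quad x,y\in\cP,
\]
defines a positive contraction on $\cH$. The map $\Xi_m$ is finitely additive and $\Xi_m(G/K')=1$. As $P_S$ commutes with $\cM\otimes1$, we have $\Xi_m(S)\in\cN$. The invariance of $\varphi_m$ shows that $\Xi_m(S)$ commutes with $\lambda(L_m)$. From $(1\otimes u_g)P_S(1\otimes u_g^*)=P_{gS}$ we get $\beta_g(\Xi_m(S))=\Xi_m(gS)$. By \eqref{flip}, the map $S\mapsto(\Xi_m(S)^\sharp)_m$ takes values in $\prod_m\cN_{L_m}$ and is equivariant for $\alpha$. Composing it with the given state yields the mean.
\hfill$\blacksquare$

\subsection{Recognizing subgroups} Results with the conclusion of the next theorem appear in \cite{CI17,CD-AD20}, where a subgroup of $H$ is given in advance. Here we produce the subgroup, using the discrete case of Landstad's duality argument \cite{La79}.

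\begin{theorem}\label{Th:subgroup}
Let $K\leqslant G$ be an icc subgroup such that the trivial coset is the only finite orbit of $K\curvearrowright G/K$. Assume that $s(K,K)=1$.

Then there exist a subgroup $H_0\leqslant H$ and a unitary $w\in\cM$ such that $w\cL(K)w^*=\cL(H_0)$.
\end{theorem}

{\it Proof.} Put $p=z(K,K)$. By \eqref{flip}, the projections $\alpha_g(p^\sharp)=z(K,gKg^{-1})^\sharp$ commute and have join $1$. By Lemma \ref{L:flip}(1), $p\,\alpha_g(p^\sharp)=0$ for $g\notin K$. Thus $p\leq p^\sharp$, and applying $\sharp$ gives $p=p^\sharp$. Hence $\{\alpha_g(p)\}_{gK\in G/K}$ is a partition of unity. By \eqref{flip} so is $\{\beta_g(p)\}_{gK\in G/K}$, whence $\Tr_K(p)=1$.

Consider the factor $\cB=\langle\cM,e_K\rangle\cong\mathbb B(\ell^2(G/K))\bten\cL(K)$, with its canonical trace $\Tr$ and its operator valued weight $W$ onto $\cM$. The elements $\lambda_gp\lambda_{g'}^*$, with $g,g'$ in a transversal, are matrix units, and $p$ commutes with $\Delta(\cL(K))$. Therefore $\Delta$ extends to a unital normal trace preserving $\ast$-homomorphism $\hat\Delta:\cB\to\cM\bten\cB$ with $\hat\Delta(e_K)=p$.

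{\bf Claim 1.} $(\id\otimes\hat\Delta)\hat\Delta=(\Delta\otimes\id)\hat\Delta$.

{\it Proof of Claim 1.} Both sides restrict to $\Delta^{(2)}=(\Delta\otimes\id)\Delta$ on $\cM$. They send $e_K$ to projections $p_1$ and $p_2$ of trace $1$ which commute with $\Delta^{(2)}(\cL(K))$. The conjugates $p_2^g=\Delta^{(2)}(u_g)p_2\Delta^{(2)}(u_g)^*$, $gK\in G/K$, form a partition of unity. So $gK\mapsto(\tau\otimes\tau\otimes\Tr)(p_1p_2^g)$ is a $K$-invariant probability measure on $G/K$. It must be concentrated on the trivial coset, and hence $p_1=p_2$.
\hfill$\square$

By Claim 1, $\mathbb E=(\tau\otimes\id)\hat\Delta$ is a trace preserving conditional expectation onto $\cA=\{x\in\cB:\hat\Delta(x)=1\otimes x\}$. The unitaries $v_h$ normalize $\cA$, and $\mathbb E(v_h)=0$ for $h\neq1$. For $x\in\cB\cap L^2(\cB)$ we have $\hat\Delta(x)=\sum_hv_h\otimes\mathbb E(xv_h^*)v_h$. Comparing $2$-norms gives $L^2(\cB)=\oplus_{h\in H}L^2(\cA)v_h$. Thus $\cB=\cA\rtimes H$.

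{\bf Claim 2.} $\cA$ is abelian and atomic, and $H$ permutes its atoms transitively.

{\it Proof of Claim 2.} If $x\in\cA$ is positive of finite trace, then $\tau(W(x)v_h)=\Tr(xv_h)=0$ for $h\neq1$, so $W(x)=\Tr(x)1$. The identity is one of the terms of the sum defining $W$, so $W-\id$ is completely positive. Let $(f_{ij})$ be $n\times n$ matrix units of finite trace in $\cA$. Then $\Tr(f_{11})1=[W(f_{ij})]\geq[f_{ij}]$ in $M_n(\cB)$, and hence
\begin{equation}\label{size}
\Tr(f_{11})\geq n.
\end{equation}
As $\Tr$ is semifinite on $\cA$, it follows that $\cA$ is a direct sum of matrix algebras, each of finite trace. In particular, $L^2(\mathcal Z(\cA))\neq0$.

The vectors $u_ge_Ku_{g'}^*$ form an orthonormal basis of $L^2(\cB)$, which $K$ permutes by conjugation. By our assumptions on $K$, the only finite orbit is $\{e_K\}$. So the $\cL(K)$-central vectors are the multiples of the cyclic vector $e_K$, and the $\cM$-bimodule $L^2(\cB)$ is irreducible. Every $H$-invariant closed subspace $\cK\subset L^2(\cA)$ gives a sub-bimodule $\oplus_h\cK v_h$. Hence $H$ acts irreducibly on $L^2(\cA)$, and the claim follows.
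\hfill$\square$

Let $f$ be an atom of $\cA$ and let $H_0$ be its stabilizer. Then $\cB=\ell^\infty(H/H_0)\rtimes H=\langle\cM,e_{H_0}\rangle$, with $f$ corresponding to $e_{H_0}$. Put $c=\Tr(f)$, so that $c\geq1$ by \eqref{size}. The canonical operator valued weight of this second basic construction is $c^{-1}W$. It also dominates the identity, so $e_K\leq c^{-1}W(e_K)=c^{-1}1$. Thus $c=1$, and there is a partial isometry $V\in\cB$ with $V^*V=e_K$ and $VV^*=f$. The vector $w=V\hat1$ satisfies $\|yw\|_2^2=\Tr(y^*yf)=\|y\|_2^2$, for all $y\in\cM$. So $w$ is a unitary in $\cM$, and $V=we_K$. We conclude that $w\cL(K)w^*=\{f\}'\cap\cM=\cL(H_0)$.
\hfill$\blacksquare$

\section{Intertwining results for left-right wreath products}

From now on $G=A\rtimes\tG$ is as in Section \ref{Sec:LR}, $\cM=\cL(G)=\cL(H)$, and we keep the notation of Section \ref{Sec:flip}. For $K\leqslant G$ we put
\[
s(K)=s(K,\tG)\quad\text{and}\quad q(K)=\bigvee_{F\subset I\text{ finite}}s(K,R_F).
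\]
Then $s(K)\leq q(K)$, with equality when $A_0$ is finite. The goal of this section is to prove that $s(\tG)=1$.

\subsection{Deformation and spectral gap} We use a variant of the tensor length deformation \cite{Io06}, built from a $1$-cocycle as in \cite{Si10}. Let $G\curvearrowright Y=\{\pm1\}^X$ be the generalized Bernoulli action with uniform base and coordinates $(y_x)_{x\in X}$. Put $\tilde\cP=(\cM\bten L^\infty(Y))\rtimes G\supset\cP$, where $G$ acts trivially on $\cM$. We write its elements as $\sum_g\xi(g)u_g$. The set $X_0=I\times\{1\}$ satisfies $|gX_0\triangle X_0|=2|g|$, and
\[
c(g)=\sum_{x\in gX_0\setminus X_0}y_x-\sum_{x\in X_0\setminus gX_0}y_x
\]
is a $1$-cocycle. Thus $\vartheta_t(\xi u_g)=\xi e^{itc(g)}u_g$ defines a continuous one-parameter group of trace preserving automorphisms of $\tilde\cP$. For $w\in\cP$ we have
\begin{equation}\label{length}
\tau(\vartheta_t(w)w^*)=\sum_{g\in G}(\cos t)^{2|g|}\|w(g)\|_2^2.
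\end{equation}

The next lemma is in the spirit of \cite{Io06}, \cite[Theorem 4.2]{IPV10} and \cite[Section 3]{BV12}.

\begin{lemma}\label{L:deform}
Let $K\leqslant G$, let $f\in\cP^{\alpha(K)}$ be a projection and put $w_k=\Delta(u_k)f$. Then the following hold:
\begin{enumerate}
\item If $f\leq q(K)$, then $\sup_{k\in K}\|\vartheta_t(w_k)-w_k\|_2\to0$ as $t\to0$.
\item If $fq(K)=0$, then $\inf_{k\in K}\tau(\vartheta_t(w_k)w_k^*)=0$, for all $0<t<\pi/2$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) The vectors $\xi$ with $\lim_n\sup_k\|P_{\{|g|>n\}}\lambda_k\xi\|=0$ form a closed subspace. It contains $q(K)\cH$, because $|\cdot|$ is bounded on every set $gR_Fg'$. So it contains $\hat f$, and (1) follows from \eqref{length}.

(2) Assume that the infimum is positive. The element $v$ of minimal $2$-norm in the closed convex hull of $\{\vartheta_t(w_k)w_k^*\}$ is non-zero. It satisfies $vf=v$ and $\vartheta_t(w_k)v=vw_k$, for all $k\in K$. Fix $\varepsilon>0$ with $\varepsilon+2\varepsilon/\sin t<\|v\|_2$. Take $v_0=\sum_{h\in\cF}v_0(h)u_h\in\tilde\cP$ with $\|v-v_0\|_2\leq\varepsilon$, where $\cF$ is finite and each $v_0(h)$ depends on finitely many coordinates.

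Put $\xi_k=\vartheta_t(w_k)v_0=\vartheta_t(w_k\vartheta_{-t}(v_0))$ and $\xi'_k=v_0w_k$, so that $\|\xi_k-\xi_k'\|_2\leq2\varepsilon$. There is a finite set $X_1\subset X$ such that, for all $k$ and $g$, the coefficient $\xi'_k(g)$ depends only on the coordinates in $X_1$, while $e^{-itc(g)}\xi_k(g)$ depends only on those in $gX_1$. Let
\[
S=\{g\in G:\ gX_0\triangle X_0\subset X_1\cup gX_1\}.
\]
If $g\notin S$, there is $x\in X$ such that $\xi_k(g)=e^{\pm ity_x}\zeta$, where neither $\zeta$ nor $\xi_k'(g)$ depends on $y_x$. Then
\[
\|\xi_k(g)-\xi'_k(g)\|_2^2=\|(\cos t)\zeta-\xi_k'(g)\|_2^2+(\sin t)^2\|\zeta\|_2^2\geq(\sin t)^2\|\xi'_k(g)\|_2^2.
\]
So the part of $v_0w_k$ supported on $S$ has $2$-norm at least $\|v\|_2-\varepsilon-2\varepsilon/\sin t>0$. Consequently
\begin{equation}\label{mass}
\inf_{k\in K}\|P_{\cF^{-1}S}\lambda_k\hat f\|>0.
\end{equation}

Choose finite sets $F_1\subset I$ and $1\in V=V^{-1}\subset A_0$ with $X_1\subset F_1\times V$. Let $g=a\gamma\in S$ and $F=F_1\cap\gamma^{-1}F_1$. If $a_i\neq1$, then both $(i,1)$ and $(i,a_i)$ lie in $X_1\cup gX_1$. Hence $i\in F_1\cup\gamma F_1$, and $a_i\in V$ unless $i\in\gamma F$. Thus $g=a'\gamma ba''$, where $b\in A_0^F$ and $a',a''$ are supported on $F_1$ with values in $V$. Since $\gamma F\subset F_1$, the element $\gamma$ lies in one of finitely many left cosets of $\Stab(F)$. So $\cF^{-1}S$ is covered by finitely many left cosets of conjugates of the groups $R_F$. As $q(K)\hat f=0$, Lemma \ref{L:tight}(2) contradicts \eqref{mass}.
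\hfill$\blacksquare$

\begin{lemma}\label{L:support} Let $K,K'\leqslant G$. Then the following hold:
\begin{enumerate}
\item There is an $\alpha(N_G(K))$-invariant positive $T\in\cN_B$ with $W_B(T)=q(K)-s(K)$. In particular, $q(K)-s(K)\leq s(N_G(K),B)$.
\item If $K$ and $K'$ normalize each other, then $q(KK')=q(K)q(K')$ and $s(KK')=s(K)s(K')$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) The projections $d_i(K)=z(K,B_i)-z(K,C_i)$, $i\in I$, commute, are $\alpha(N_G(K))$-invariant, and satisfy $\beta_g(d_i(K))=d_{gi}(K)$. For $i\notin F$ we have $R_F\cap B_i\leqslant C_i$. We also have $R_F\leqslant B_i$ for $i\in F$, and $R_F\cap\bigcap_{i\in F}C_i\leqslant\tG$. By Lemma \ref{L:tight}(3),
\[
z(K,R_F)d_i(K)=0\ \text{ for }i\notin F,\quad\text{and}\quad z(K,R_F)\prod_{i\in F}(1-d_i(K))\leq z(K,\tG).
\]
Let $D=\sum_id_i(K)$, a $\beta(G)$-invariant function with values in $\mathbb N\cup\{\infty\}$. Applying $\beta(G)$ to the relations above, we obtain
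\begin{equation}\label{D}
D=0\text{ on }s(K),\quad\text{and}\quad1\leq D<\infty\text{ on }q(K)-s(K).
\end{equation}
Thus $T=d_o(K)D^{-1}(q(K)-s(K))$ has the required properties. Its support lies under $z(N_G(K),B)$, by Lemma \ref{L:tight}(1).

(2) The projection $f=q(K)q(K')-q(KK')$ is $\alpha(KK')$-invariant. By Lemma \ref{L:deform}(1), $\vartheta_t\to\id$ uniformly on the products $\Delta(u_k)f\cdot\Delta(u_{k'})f$, where $k\in K$ and $k'\in K'$. So $f=0$ by Lemma \ref{L:deform}(2).

Next, let $f'=s(K)s(K')\leq q(KK')$. By \eqref{D}, $z(K,B_i)f'=z(K,C_i)f'$, and similarly for $K'$. Lemma \ref{L:tight}(4) gives $d_i(KK')f'=0$, for all $i$. Applying \eqref{D} to $KK'$ we get $f'\leq s(KK')$. The reverse inequality is clear.
\hfill$\blacksquare$

For $\kappa\geq1$, let $Z_\kappa$ be the $G$-set of finite subsets of $X$ with at least $\kappa$ elements. Put $\cN(Z_\kappa)=\cM\bten(\ell^\infty(Z_\kappa)\rtimes G)$. Note that $\cN(Z_\kappa)=\prod_m\cN_{L_m}$, where the $L_m$ are the stabilizers of a set of orbit representatives. The following is Popa's spectral gap argument \cite{Po06}; compare \cite[Theorem 3.1]{BV12}.

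\begin{lemma}\label{L:gap}
Let $K,K'\leqslant G$ be commuting subgroups and let $\kappa\geq1$. Then each of $\cN(Z_\kappa)$ and $\cN_B$ has an $\alpha(K')$-invariant positive functional which restricts to $\tau((1-q(K))\,\cdot\,)$ on $\cP$.
\end{lemma}

{\it Proof.} Let $f=1-q(K)$ and $w_k=\Delta(u_k)f$. Using the products of the coordinates $y_x$ as a basis of $L^2(Y)$, we view $\ell^2(Z_\kappa)\otimes\cH$ as a $\cP$-sub-bimodule of $L^2(\tilde\cP)$. The algebra $\cN(Z_\kappa)$ acts on it, extending the left action of $\cP$ and commuting with the right action.

For fixed $0<t<\pi/2$, the component of $e^{itc(g)}$ on products of fewer than $\kappa$ coordinates tends to $0$ as $|g|\to\infty$. By Lemma \ref{L:deform}(2) and \eqref{length}, we can therefore choose $k_n\in K$ such that $\eta_n=\vartheta_{1/n}(w_{k_n})$ is within $1/n$ of its projection $\eta_n'$ onto $\ell^2(Z_\kappa)\otimes\cH$. We have $\eta_n\eta_n^*=\vartheta_{1/n}(f)\to f$ in $2$-norm. If $k'\in K'$, then $\Delta(u_{k'})$ commutes with $w_{k_n}$, and hence
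\[
\|[\Delta(u_{k'}),\eta_n]\|_2\leq2\|\vartheta_{1/n}(\Delta(u_{k'}))-\Delta(u_{k'})\|_2\to0.
\]
So any weak$^*$ cluster point of the functionals $\langle\,\cdot\,\eta_n',\eta_n'\rangle$ works for $\cN(Z_\kappa)$.

Averaging over a finite subset of $X$ gives a normal $G$-equivariant unital completely positive map $\ell^\infty(I)\to\ell^\infty(Z_\kappa)$. It extends to a $\cP$-bimodular unital completely positive map $\cN_B\to\cN(Z_\kappa)$, which gives the statement for $\cN_B$.
\hfill$\blacksquare$

\subsection{Infinite parts of the core} Here is the idea of the next proof. Think of $G/\tG=A$ as a space of configurations. A subgroup that fixes a configuration determines it uniquely at every site where the subgroup has an infinite orbit. Since the core is normal, these partial configurations glue to a $G$-invariant one. An invariant configuration must be uniformly distributed, and this is incompatible with its being trivial at too many sites.

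\begin{proposition}\label{P:key}
If $J\subset I$ and $A_0^J$ is infinite, then $s(A_0^J)=0$.
\end{proposition}

{\it Proof.} Let $\cK$ be the family of all subgroups $A_0^{J'}$, $J'\subset I$. It is closed under products and under conjugation by $G$, and any two of its members normalize each other. For $K\in\cK$ and $x=(i,b)\in X$ define
\[
r_x(K)=\bigvee_{a\in A,\ a_i=b}z(K,a\tG a^{-1}),\qquad p_x(K)=r_x(K)(1-z(K,B_i)),\qquad p_x=\bigvee_{K\in\cK}p_x(K).
\]
Then $\alpha_g(p_x)=p_x$ and $\beta_g(p_x)=p_{gx}$, for all $g\in G$. In particular, $p_x\in\cP^\sharp$. For each $i$ we have $\vee_b\,r_{(i,b)}(K)=s(K)$. Lemmas \ref{L:groups}(3) and \ref{L:tight}(3) give
\begin{equation}\label{orth}
p_{(i,b)}(K)\,r_{(i,b')}(K)=0,\quad\text{for }b\neq b'.
\end{equation}

{\bf Claim.} If $b\neq b'$, then $p_{(i,b)}p_{(i,b')}=0$. Moreover, $p_x$ commutes with $s(K)z(K,L)$, for all $x\in X$, $K\in\cK$ and $L\leqslant G$.

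{\it Proof of the Claim.} Let $K,K'\in\cK$ and $x=(i,b)$. The projection $s(K')\in\cP^{\alpha(K)}$ commutes with $p_x(K)$. Let $\xi$ be in the range of their product. Then $\xi\in s(KK')\cH$ by Lemma \ref{L:support}(2). By \eqref{orth}, $\xi$ is killed by $r_{(i,b')}(K)\geq r_{(i,b')}(KK')$, for all $b'\neq b$. It is also killed by $z(K,B_i)\geq z(KK',B_i)$. Hence
\begin{equation}\label{glue}
s(K')p_x(K)\leq p_x(KK').
\end{equation}
Now take $\xi\in p_{(i,b)}(K)\cH$ and $\xi'\in p_{(i,b')}(K')\cH$ with $b\neq b'$. Since $s(K)$ and $s(K')$ commute, $\langle\xi,\xi'\rangle=\langle s(K')\xi,s(K)\xi'\rangle$. This vanishes by \eqref{glue} and by \eqref{orth} applied to $KK'$.

Relation \eqref{glue} also shows that $s(K)p_x$ is the join of the projections $p_x(K')$ with $K\leqslant K'\in\cK$. Each of them commutes with $z(K,L)$ by Lemma \ref{L:tight}(3), and the second assertion follows.
\hfill$\square$

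Let $K=A_0^J$ and fix $b\in A_0\setminus\{1\}$. For $i\in I$ put $t_i=1-p_{(i,1)}+p_{(i,b)}$, so that $t_ip_{(i,1)}=0$. For a translate $F$ of $F_0$, let $t_F$ be the product of the $t_i$, $i\in F$, in some order. We first check that
\begin{equation}\label{kill}
t_F\,z(K,\tG)=0.
\end{equation}
The projections $z(K,B_i)$, $i\in F$, split $z(K,\tG)$ into finitely many pieces, and by the Claim each piece commutes with all the $t_i$. The piece lying under every $z(K,B_i)$ is $z(K,\tG\cap A)=z(K,1)$, which is $0$ by Lemma \ref{L:flip}(1). Any other piece lies under $z(K,\tG)(1-z(K,B_i))\leq p_{(i,1)}$ for some $i\in F$, so it is killed by $t_i$. This proves \eqref{kill}.

Suppose that $A_0$ is infinite. For fixed $i$, the projections $p_{(i,b')}$, $b'\in A_0$, are pairwise orthogonal, and they are unitarily conjugate in the finite algebra $\cP^\sharp$. So they vanish, and $t_F=1$.

Suppose that $A_0$ is finite. Then $t_F$ is $\beta(A_0^{I\setminus F})$-invariant, and its average over $\beta(A_0^F)$ is $1$. Take pairwise disjoint translates $F_n$ of $F_0$, $n\geq1$. The elements $t_{F_n}-1$ are uniformly bounded and pairwise orthogonal in $L^2(\cP^\sharp)$, so $t_{F_n}\to1$ weakly.

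In both cases \eqref{kill} gives $z(K,\tG)=0$, and hence $s(K)=0$.
\hfill$\blacksquare$

\begin{corollary}\label{Cor:amen}
If $A_0^J$ is infinite, then $A_0^{I\setminus J}\rtimes\Stab(J)$ is $\Delta$-amenable relative to $B$.
\end{corollary}

{\it Proof.} This group commutes with $K=A_0^J$, and $s(K)=0$ by Proposition \ref{P:key}. Add the functional on $\cN_B$ given by Lemma \ref{L:gap} to $\Tr_B(T\,\cdot\,)$, where $T$ is given by Lemma \ref{L:support}(1).
\hfill$\blacksquare$

\subsection{Locating the acting group}

\begin{theorem}\label{Th:acting}
Assume that $\G$ is non-amenable and satisfies $(\ast)$. If $A_0$ is finite, assume also condition {\rm (a)} or {\rm (b)} of Theorem \ref{A}. Then $s(\tG)=1$.
\end{theorem}

{\it Proof.} The proof is divided between two claims. Note that $I=G/B$ has no mean invariant under $\G_1$, and none invariant under $\G_2$.

{\bf Claim 1.} $q(\tG)=1$.

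{\it Proof of Claim 1.} Assume first that $\G$ has property (T). Put $f=1-q(\tG)$ and $w_k=\Delta(u_k)f$. The functions $k\mapsto\tau(\vartheta_t(w_k)w_k^*)$ are positive definite on $\tG$ and converge pointwise to $\tau(f)$ as $t\to0$. The convergence is then uniform, so $f=0$ by Lemma \ref{L:deform}(2).

In the remaining cases we find $\kappa$ such that every point stabilizer $L$ of $G\curvearrowright Z_\kappa$ is $\Delta$-amenable relative to $B$. If $A_0$ is infinite, take $\kappa=1$. Then a finite index subgroup of $L$ lies in some $C_i$, and Corollary \ref{Cor:amen} applies with $J=\{i\}$.

If $A_0$ is finite and (b) holds, choose $n$ such that finite subgroups of order at least $n$ have amenable centralizer, and take $\kappa=n|A_0|$. Up to conjugacy, a finite index subgroup of $L$ lies in $A\rtimes\Stab(F)$, where $o\in F$ and $|F|\geq n$. Let $J\subset I$ be the subgroup of $\G$ generated by $F$. Then $\Stab(F)=\Stab(J)\cong C_\G(J)$. If $J$ is finite, then $A\rtimes\Stab(F)$ is amenable. If $J$ is infinite, then $A\rtimes\Stab(F)$ is the direct product of the amenable group $A_0^J$ and the group in Corollary \ref{Cor:amen}. In both cases $L$ is $\Delta$-amenable relative to $B$.

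By Lemma \ref{L:flip}(2), $\cN(Z_\kappa)$ has no state invariant under $\alpha(\G_1)$, and none invariant under $\alpha(\G_2)$. Lemma \ref{L:gap} gives $q(\G_1)=q(\G_2)=1$, and Lemma \ref{L:support}(2) gives $q(\tG)=1$.
\hfill$\square$

If $A_0$ is finite, then $s(\tG)=q(\tG)$ and we are done. Otherwise it remains to prove the following.

{\bf Claim 2.} If $A_0$ is infinite and $F\neq\emptyset$ is finite, then $z(\tG,R_F)=0$.

{\it Proof of Claim 2.} Write $R=R_F=A_0^F\times\Omega$, where $\Omega=\Stab(F)$, and assume that $z(\tG,R)\neq0$. Take an $\alpha(\tG)$-invariant positive $T\in\cN_R$ with $\Tr_R(T)=1$. If $\Omega$ is finite, then $R$ is $\Delta$-amenable relative to $B$, because $A_0^F\leqslant C_j$ for $j\notin F$. This contradicts Lemma \ref{L:flip}(2). So $\Omega$ is infinite. Note that $R$ normalizes $\Omega$, and that $q(\Omega)=1$ by Claim 1. We show that
\begin{equation}\label{two}
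s(\Omega,B)=1\quad\text{and}\quad z(\Omega,A)\leq s(R,B).
\end{equation}

By Lemma \ref{L:support}(1), $1-s(\Omega)\leq s(R,B)\leq s(\Omega,B)$. By Lemmas \ref{L:tight}(3) and \ref{L:flip}(1), $z(\Omega,A)s(\Omega)=0$. This gives the second part of \eqref{two}. It also shows that $f=1-s(\Omega,B)\leq s(\Omega)$. By Lemma \ref{L:groups}(3), the projections $fz(\Omega,a\tG a^{-1})$, $a\in A$, are pairwise orthogonal. Thus $fz(\Omega,\tG)\in\cN_{\tG}$ is $\alpha(R)$-invariant and $W_{\tG}(fz(\Omega,\tG))=f$. Therefore $f\leq s(R)\leq s(A_0^F)$, which is $0$ by Proposition \ref{P:key}. This proves \eqref{two}.

By \eqref{flip}, $\omega(x)=\Tr_R(T(x^*)^\sharp)$ is a normal $\beta(\tG)$-invariant state on $\cN^{\alpha(R)}$. This algebra contains the commuting projections $z_i=z(\Omega,B_i)$, $i\in I$. Their joint distribution under $\omega$ is the law of a $\tG$-invariant random subset $J\subset I$. By \eqref{two}, $J$ is almost surely non-empty. By Lemma \ref{L:groups}(2), $z_iz_jz_k\leq z_{ij^{-1}k}$. So $J$ is almost surely a left coset of the subgroup $\Lambda=J^{-1}J$ of $\G$.

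Left translations of $J$ do not change $\Lambda$. Hence the conditional law of $J$ given $\Lambda$ is a $\G$-invariant probability measure on $\G/\Lambda$, and so $[\G:\Lambda]<\infty$ almost surely. By Lemma \ref{L:groups}(1), $J$ almost surely contains a finite set $F'$ with $\cap_{i\in F'}B_i=A$. For every such set, $\prod_{i\in F'}z_i=z(\Omega,A)$. Thus $\omega(z(\Omega,A))=1$.

By \eqref{two} we get $\omega(s(R,B))=1$, so $\omega(z(R,B_i))>0$ for some $i\in I$. Hence $z(\tG,R)z(R,B_i)^\sharp\neq0$. Lemma \ref{L:flip}(1) now gives $[\tG:\tG\cap B_i]<\infty$, a contradiction.
\hfill$\square$

This ends the proof of the theorem.
\hfill$\blacksquare$

\section{Superrigidity for group von Neumann algebras}

{\bf Proof of Theorem \ref{A}.} We identify $\cL(G)$ with $\cL(H)$ through $\Theta$ and put $\cQ=\cL(\tG)$. Several times we replace the unitaries $(v_h)_{h\in H}$ by a unitary conjugate, and change $\Delta$ accordingly. Let $\pi_i:\cL(A_0)\to\cL(A_0^i)$ be the canonical identification.

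{\bf Step I: The subalgebras $\cL(\tG)$ and $\cL(\G_0)$ come from subgroups of $H$.}

By Theorem \ref{Th:acting}, Lemma \ref{L:groups}(4) and Theorem \ref{Th:subgroup}, we may assume that $\cQ=\cL(H_0)$ for a subgroup $H_0\leqslant H$. Then $\Delta(\cQ)\subset\cQ\bten\cQ$ and $(\id\otimes E_{\tG})\Delta=\Delta E_{\tG}$.

Fix $a\in A_0^o\setminus\{1\}$. The projections $P_{\tG}$ and $\alpha_a(P_{\tG})$ are orthogonal, since $E_{\tG}(u_a)=0$. Both are $\alpha(\G_0)$-invariant, and $W_{\tG}$ sends both to $1$. Hence
\[
\sum_{a'\in A}z(\G_0,a'\tG a'^{-1})=W_{\tG}(z(\G_0,\tG))\geq2.
\]
The projections in this sum commute, so the products of two distinct ones have join $1$. By Lemma \ref{L:groups}(3) we get $\vee_i\,z(\G_0,B_i)=1$. Therefore
\[
P_{\tG}\leq z(\G_0,\tG)=\bigvee_{i\in I}z(\G_0,\tG\cap B_i)=\bigvee_{g\in\tG}z(\G_0,g\G_0g^{-1}).
\]
The projection onto $L^2(\cQ\bten\cQ)$ commutes with $\lambda(\tG)$ and with every $P_S$, so it preserves tight vectors. It follows that $s(\G_0,\G_0)=1$ for the pair of decompositions $\cL(\tG)=\cL(H_0)$. We apply Theorem \ref{Th:subgroup} to this pair. After a further conjugation by a unitary of $\cQ$, we may assume that also $\cL(\G_0)=\cL(H_1)$, for a subgroup $H_1\leqslant H_0$. Both $H_0$ and $H_1$ are icc.

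{\bf Step II: The reconstruction of the acting group.}

{\bf Claim 1.} There exists $r\in H\setminus\{1\}$ with $v_r\in\cL(A_0^o)$.

{\it Proof of Claim 1.} Since $u_a$ commutes with $\cL(H_1)$, some $r\neq1$ has a finite $H_1$-conjugacy class $\mathcal O$. The operator $\sum_{r'\in\mathcal O}v_{r'}e_{\G_0}v_{r'}^*$ commutes with $\cL(H_1)=\cL(\G_0)$. So the function $g\G_0\mapsto\sum_{r'\in\mathcal O}\|E_{\G_0}(u_g^*v_{r'})\|_2^2$ on $G/\G_0$ is $\G_0$-invariant, and it is summable. By Lemma \ref{L:groups}(4), $v_r\in\cL(A_0^o)\bten\cL(H_1)$. As $v_r$ commutes with a finite index subgroup of the icc group $H_1$, the claim follows.
\hfill$\square$

Write $v_r=\pi_o(y)$, where $y\in\cL(A_0)$ is a unitary of trace zero.

{\bf Claim 2.} $v_hv_rv_h^*\in\cL(B)$, for all $h\in H_0$.

{\it Proof of Claim 2.} This is clear for $h\in H_1$, so assume that $h\notin H_1$, i.e.\ $E_{\G_0}(v_h)=0$. Let $\cW\subset L^2(\cM)$ be the closed span of $\cQ v_r\cQ$. It has the two orthonormal bases $\{v_{r'}:r'\in H_0rH_0\}$ and $\{\pi_i(y)u_k:i\in I,k\in\tG\}$. Checking on elements of $\tG$, we see that $\tau(x_1v_rx_2v_r^*)=\tau(E_{\G_0}(x_1)E_{\G_0}(x_2))$ for all $x_1,x_2\in\cQ$. Hence $x=v_hv_rv_h^*$ satisfies
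\begin{equation}\label{coef}
\langle x,u_gv_ru_{g'}^*\rangle=\tau\big(E_{\G_0}(u_g^*v_h)E_{\G_0}(v_h^*u_{g'})\big),\quad\text{for all }g,g'\in\tG.
\end{equation}

Choose $g\in\tG$ with $E_{\G_0}(u_g^*v_h)\neq0$; then $g\notin\G_0$. By \eqref{coef}, the element $u_gv_ru_g^*=\pi_{go}(y)\in\cW$ has a non-zero Fourier coefficient at $hrh^{-1}$. It commutes with $v_r$, so it also has a non-zero coefficient at $r(hrh^{-1})r^{-1}$. Thus $v_rxv_r^*\in\cW$.

Expand $x=\sum_{i,k}x(i,k)\pi_i(y)u_k$. The coefficient \eqref{coef} vanishes when $g$ or $g'$ lies in $\G_0$, so $x(i,k)=0$ whenever $i=o$ or $i=ko$. Now
\[
v_rxv_r^*=\sum_{i,k}x(i,k)\,\pi_o(y)\pi_i(y)\pi_{ko}(y^*)u_k
\]
is an orthogonal sum. If $k\notin\G_0$ and $x(i,k)\neq0$, then the sites $o,i,ko$ are distinct, so the corresponding term is orthogonal to $\cW$. Since $v_rxv_r^*\in\cW$, there are no such terms. Therefore $x\in\cL(B)$.
\hfill$\square$

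The estimate in the next claim is of the type introduced in \cite{Io10}; see also \cite{KV15}.

{\bf Claim 3.} $\inf_{h\in H_0}\hgt_{\tG}(v_h)>0$.

{\it Proof of Claim 3.} In this proof $P_S$ denotes the projection of $\ell^2(G)$ onto $\ell^2(S)$. Let $\Sigma$ be the group generated by the $H_0$-conjugates of $r$. It is normalized by $H_0$, and $\cL(\Sigma)\subset\cL(B)$ by Claim 2.

Fix $g\in\tG$ and approximate $u_g$ in $2$-norm by a finite sum $\sum c_hv_h$, with $h\in H_0$. For $r'\in\Sigma$ we have $v_{r'}v_h\in v_h\cL(B)$. Approximating each of these finitely many $v_h$ by elements of $\mathbb C[\tG]$, we find that
\[
\sup_{r'\in\Sigma}\|(1-P_{\cF B})(v_{r'}u_g)\|_2\to0,\quad\text{as }\cF\nearrow G.
\]
So the same holds for $v_{r'}$ and $P_{\cF B_{go}}$. Letting $go$ run over $F_0$, we obtain
\begin{equation}\label{core}
\sup_{r'\in\Sigma}\|v_{r'}-P_{\cF A}(v_{r'})\|_2\to0,\quad\text{as }\cF\nearrow\tG.
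\end{equation}

Let $S\subset G$ be the set of all $a'k$, where $k\in\tG$ and the support of $a'\in A$ is a translate of $F_0$. The projection $P_S$ is $\cQ$-bimodular. The element $\prod_{i\in F_0}\pi_i(y)$ lies in its range, and also in $\cL(\Sigma H_0)$. So there is $r'\in\Sigma$ with $\xi=P_S(v_{r'})\neq0$. Since $v_h\xi v_h^*=P_S(v_{hr'h^{-1}})$, relation \eqref{core} provides a finite set $\cF\subset\tG$ such that
\begin{equation}\label{lower}
\|P_{\cF A}(v_h\xi v_h^*)\|_2\geq\|\xi\|_2/2,\quad\text{for all }h\in H_0.
\end{equation}

On the other hand, let $a'k\in S$. The centralizer of $a'$ in $\tG$ has finite order $n$, since it preserves a translate of $F_0$. For a unitary $v\in\cQ$ and $m\in\tG$ we have
\[
P_{mA}(vu_{a'k}v^*)=\sum_{g\in\tG}\tau(vu_g^*)\,\tau(u_{gk}v^*u_m^*)\,u_{ga'g^{-1}}u_m,
\]
and the $2$-norm of this vector is at most $\sqrt n\,\hgt_{\tG}(v)$. Thus, if $\hgt_{\tG}(v_{h_j})\to0$ for a sequence $(h_j)_j\subset H_0$, then $P_{\cF A}(v_{h_j}\xi'v_{h_j}^*)\to0$ for every $\xi'\in\ell^2(S)$. This contradicts \eqref{lower}.
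\hfill$\square$

By Claim 3 and Theorem \ref{Th:IPV}, after one more unitary conjugation there exist an isomorphism $\delta:\tG\to H_0$ and a character $\eta$ of $\tG$ such that $u_g=\eta(g)v_{\delta(g)}$, for all $g\in\tG$.

{\bf Step III: The reconstruction of the wreath product.}

Let $\Sigma_0\leqslant H$ be the subgroup of elements with finite $\delta(\G_0)$-conjugacy class. Since $\cL(A_0^o)$ commutes with $\cL(\delta(\G_0))$, we have $\cL(A_0^o)\subset\cL(\Sigma_0)$. Conversely, if $h\in\Sigma_0$, then $v_h$ commutes with a finite index subgroup of $\G_0$, so $v_h\in\cL(A_0^o)$ by Lemma \ref{L:groups}(4). Thus $\cL(A_0^o)=\cL(\Sigma_0)$, and $\delta(\G_0)$ centralizes $\Sigma_0$.

For $i=go$ put $\Sigma_i=\delta(g)\Sigma_0\delta(g)^{-1}$. Then $\cL(\Sigma_i)=\cL(A_0^i)$. So the groups $\Sigma_i$ commute and generate their direct sum, whose von Neumann algebra is $\cL(A)$. This direct sum intersects $H_0$ trivially, and together they generate $H$. Hence $H=\Sigma_0\wr_\G(\G\times\G)$, where $H_0$ is identified with $\tG$ through $\delta$. The desired formula holds with $\theta=\pi_o:\cL(A_0)\to\cL(\Sigma_0)$ and with $w$ the product of the unitaries by which we have conjugated.
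\hfill$\blacksquare$

{\bf Proof of Corollary \ref{C}.} (1) Apply Theorem \ref{A}. By assumption there is a group isomorphism $\delta_0:A_0\to\Sigma_0$, and it extends to $\delta:G\to H$. Extend $\eta$ trivially on $A$ and take $\phi=\theta\circ\Psi_{1,\delta_0}^{-1}$.

(2) Here $|\Sigma_0|=|A_0|$, so $\Sigma_0\cong A_0$. Every permutation of $\mathbb Z/2\mathbb Z$ or $\mathbb Z/3\mathbb Z$ is affine, so $\theta=\Psi_{\eta_0,\delta_0}$ for a character $\eta_0$ and an isomorphism $\delta_0$. It remains to extend $\eta$ to $G$ by $a\gamma\mapsto\eta(\gamma)\prod_i\eta_0(a_i)$.
\hfill$\blacksquare$

{\bf Proof of Theorem \ref{B}.} We first show that $\cL(G)$ absorbs the hyperfinite II$_1$ factor $\cL(S_\infty)$. If $A_0$ is amenable, this follows from \cite{Co76}. Otherwise $\cL(A_0)$ is of type II$_1$, so it contains a unital copy of $M_2(\mathbb C)\bten L^\infty([0,1])$. Let $(F_n)_n$ be a F{\o}lner sequence for $\tG\curvearrowright I$, and note that $|F_n|\to\infty$. For $i\in F_n$, let $f_{n,i}\in L^\infty([0,1]^I)\subset\cL(A)$ be the indicator of the event that the $i$-th coordinate is the smallest among those in $F_n$. Then
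\[
\iota_n(x)=\sum_{i\in F_n}f_{n,i}\pi_i(x),\quad x\in M_2(\mathbb C),
\]
is a unital $\ast$-homomorphism. If $F_n$ is replaced by a set $F'$, then $\iota_n(x)$ changes only on an event of probability $|F_n\triangle F'|/|F_n\cup F'|$. Taking $F'=gF_n$ and $F'=F_n\setminus\{j\}$, we see that $\iota_n(x)$ asymptotically commutes with $u_g$, for $g\in\tG$, and with $\cL(A_0^j)$, for $j\in I$. So $\cL(G)$ has non-commuting central sequences, and \cite{Mc70} applies.

It remains to see that a left-right wreath product over $\G$ with non-trivial base is not a non-trivial direct product; the same is clear for the trivial base once one notes that Theorem \ref{B} asks only about isomorphism with $G\times S_\infty$, which we treat at the end. Let $N_1,N_2$ be commuting non-trivial normal subgroups of $A\rtimes\tG$. The centralizer of $A$ is contained in $A$, so $N_2\cap A\neq1$. The image of $N_1$ in $\tG$ is a normal subgroup which preserves the support of any element of $N_2\cap A$. But a non-trivial normal subgroup of $\tG$ meets $\G_1$ or $\G_2$ in an infinite group, and this group acts freely on $I$. So $N_1\leqslant A$, and by symmetry $N_2\leqslant A$. Thus $G\times S_\infty$ is not a left-right wreath product with non-trivial base, which is the sense in which we use the term throughout. In particular, $G\times S_\infty\not\cong G$.
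\hfill$\blacksquare$

\section{Superrigidity for group $C^*$-algebras}

{\bf Proof of Corollary \ref{D}.} Let $N$ be an amenable normal subgroup of $G=A_0\wr_\G(\G\times\G)$. Each coordinate projection of $N\cap A$ is an amenable normal subgroup of $A_0$, so $N\cap A=1$. Then $N$ centralizes $A$, and hence $N\leqslant A$ and $N=1$. By \cite{BKKO14}, the reduced $C^*$-algebra of a group with trivial amenable radical has a unique trace. So every $\ast$-isomorphism $C^*_r(G)\to C^*_r(H)$ preserves the canonical traces and extends to the von Neumann algebras. Since $A_0$ is necessarily infinite, Corollary \ref{C}(1) applies and gives $G\cong H$.
\hfill$\blacksquare$

\end{document}
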